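\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\bs}{\mathbf s}
\newcommand{\bt}{\mathbf t}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rra}{\Rightarrow}

\begin{document}

\title{Quantized stacky symplectic groupoids and star products}
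\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The program of Karasev, Weinstein and Zakrzewski asks one to integrate a Poisson manifold to a symplectic groupoid, and then to quantize the groupoid multiplication to an associative product. Stacky groupoids settle the first step for all Poisson manifolds. We settle the second step to all orders in $\hbar$: the multiplication of the universal stacky symplectic groupoid of any Poisson manifold is quantized by an associative semiclassical Fourier integral operator. Up to equivalence, these quantizations are in 1-1 correspondence with star products.
\end{abstract}

\tableofcontents

\section{Introduction}

Karasev \cite{Ka}, Weinstein \cite{We} and Zakrzewski \cite{Za} proposed to quantize a Poisson manifold $M$ in two steps. One first integrates $M$ to a symplectic groupoid. One then applies the dictionary of semiclassical analysis, in which a symplectic manifold becomes a space of wave functions and a canonical relation becomes a Fourier integral operator. The graph of the groupoid multiplication is a canonical relation, and it should become an associative product.

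The first step is obstructed among manifolds \cite{CF}, but it can always be taken among stacks \cite{TZ1,TZ2}. Zhu \cite{Z1} showed that the resulting stacky groupoid amounts to a Lie 2-groupoid $X_2\Rrightarrow X_1\rra X_0$ of finite dimensional manifolds. This paper is about the second step.

That step is understood for special Poisson structures, such as constant or fibrewise linear ones, where the product is a convolution \cite{We,NWX,Ha}. For a general Poisson structure there is a complete formal theory. A \emph{star product} is an associative product on $\cA=C^\infty(M,\C)[[\hbar]]$, given by a series of bidifferential operators, with unit $1$ and
\[
f\star g=fg+O(\hbar),\qquad f\star g-g\star f=i\hbar\{f,g\}+O(\hbar^2).
\]
An \emph{equivalence} of star products is an isomorphism $\id+O(\hbar)$ given by a series of differential operators. Kontsevich \cite{Ko} proved that star products exist, and that they are classified by formal deformations of the Poisson structure. However, a star product cannot be applied to waves $e^{i\varphi/\hbar}$, because infinitely many of its terms then have the same order. It sees only the Taylor series of the groupoid along the units \cite{CDF,Kb}.

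The non-formal problem was treated to low order in $\hbar$ by Karasev and Maslov \cite{KM}. Cattaneo, Dherin and Weinstein \cite{CDW} developed a framework of Fourier integral operators for it. Near the units in $T^*\R^n$ it asks for an associative product
\begin{equation}\label{eq:intro}
(u*v)(x)=\frac1{(2\pi\hbar)^{2n}}\int e^{iS(p,q,x)/\hbar}\,a(p,q,x;\hbar)\,\hat u(p)\,\hat v(q)\,dp\,dq,
\qquad a\sim\sum_{m\ge0}\hbar^ma_m .
\end{equation}
Here $\hat u$ is the semiclassical Fourier transform and $S$ generates the groupoid multiplication. Cabrera \cite{Ca} constructed a canonical $S$ and identified its Taylor series with the tree part of Kontsevich's formula. Cabrera and Ledesma \cite{CL} solved the associativity equation for $a_0$. Each further $a_m$ meets an obstruction in a third cohomology group. To our knowledge the existence of the full amplitude has remained open, even near the units. Related approaches are the functional integral over the 2-groupoid proposed in \cite{La}, and the Toeplitz construction of star products for symplectic Lie algebroids in \cite{CLM}.

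Three questions thus remain:
\begin{itemize}
\item Does every Poisson manifold carry a product like \eqref{eq:intro} which is associative to all orders?
\item Does it extend over the whole groupoid, even when this is a stack?
\item How many such products are there?
\end{itemize}

We formulate them on the Lie 2-groupoid $X$ of the universal stacky symplectic groupoid $\cG$ of $M$. We choose $X_1$ to be open in a cotangent bundle (Definition \ref{def:chart}). A \emph{quantization} of $X$ attaches to each 2-simplex the germ of an elliptic bilinear Fourier integral operator. Each 3-simplex must give an associativity identity, and each degenerate 2-simplex a unit identity (Definition \ref{def:quant}). Our answer is the following.

\begin{thm}\label{thm:main}
Let $M$ be any Poisson manifold. Restriction to non-oscillating functions is an equivalence from the category of quantizations of $X$ to the category of star products on $M$, the morphisms on both sides being equivalences. In particular $X$ always has a quantization, and its quantizations are classified by the formal deformations of the Poisson structure.
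\end{thm}

No regularity, integrability, integrality or polarization is assumed. Near the units the stack is not needed to state the result.

\begin{thm}\label{thm:local}
For every Poisson manifold $M$ there are a neighborhood $W$ of the zero section of $T^*M$ and an elliptic bilinear Fourier integral operator $*$, associated with the multiplication of the local symplectic groupoid, such that
\[
(u*v)*w=u*(v*w)+O(\hbar^\infty)
\]
for all $u,v,w$ microlocalized in $W$. On non-oscillating functions $*$ is asymptotic to a star product, whose equivalence class can be prescribed. For $M=\R^n$ the product has the form \eqref{eq:intro}, and the star product can be taken to be Kontsevich's formula itself.
\end{thm}

\begin{thm}\label{thm:global}
A quantization of $X$ makes the compactly microlocalized wave functions on $\cG$, modulo $O(\hbar^\infty)$, into an associative algebra $\fA$. If the star product satisfies $\overline{f\star g}=\bar g\star\bar f$, then the inverse map of $\cG$ is quantized by an involution of $\fA$.
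\end{thm}

We use Kontsevich's theorem and do not reprove it. All our identities hold modulo $O(\hbar^\infty)$ on compact subsets of phase space, and we make no claim about $C^*$-completions at a fixed value of $\hbar$.

The proof never solves the associativity equation directly. We first let the star product act on $X_1$ from the left and from the right. The multiplication is then the unique normalized solution of a \emph{linear} system, and associativity follows from uniqueness. The left and right actions go back to \cite{KM} and, formally, to \cite{Kb}. Our use of highly connected source fibres follows the van Est argument of \cite{Cr}. We need these fibres to be 2-connected, which is exactly what the stacky groupoid provides.

\section{Symplectic Lie 2-groupoids}

Let $M$ be a Poisson manifold of dimension $n$. By \cite{TZ1,TZ2} there is an \'etale stacky Lie groupoid $\cG=\cG(T^*M)\rra M$ of dimension $2n$ with a multiplicative symplectic form. The unit is Lagrangian, the target $\bt$ is Poisson, the source $\bs$ is anti-Poisson, and $\{\bt^*f,\bs^*g\}=0$. Hence the Hamiltonian vector fields of the functions $\bt^*f$ identify $\bt^*T^*M$ with $\ker d\bs$, and likewise with $\bs$ and $\bt$ exchanged. By \cite{Z2} the source fibres of $\cG$ are 2-connected. Nothing else about $\cG$ will be used.

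\subsection{The description by simplices}

Let $Y\to\cG$ be an \'etale chart to which the unit lifts as an embedding $e:M\to Y$. Such charts exist by \cite[Lemma 3.3]{Z1}. The \'etale groupoid $B=Y\times_\cG Y\rra Y$ of \emph{bigons} presents $\cG$. It acts on $Y$ by local symplectomorphisms preserving $\bs$ and $\bt$.

The Lie 2-groupoid $X$ of \cite[Theorem 4.1]{Z1} has $X_0=M$ and $X_1=Y$. A 2-simplex consists of edges $(g_{01},g_{12},g_{02})$ in $Y$ and an isomorphism $g_{01}g_{12}\cong g_{02}$ in $\cG$. A 3-simplex consists of four 2-simplices compatible with the associator. We write $v_j:X_k\to M$ for the vertices, so that $\bt(g_{lj})=v_l$ and $\bs(g_{lj})=v_j$. We regard $M\subset X_k$ as the totally degenerate simplices. The manifolds $M$ and $Y$ are Hausdorff, while $B$, $X_2$ and $X_3$ need not be. For $1\le k\le3$ this description gives the following.

\begin{itemize}
\item[(X1)] The map $(g_{01},\dots,g_{k-1,k}):X_k\to Y\times_M\dots\times_MY$ is \'etale and surjective. Each edge map $X_k\to Y$ is a submersion.
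\item[(X2)] A bigon $h\to h'$ is the same as a 2-simplex with edges $(e,h,h')$. For each edge, $B$ acts on $X_k$ by replacing that edge with an isomorphic one. These actions commute, and the quotient stack is $\cG_k=\cG\times_M\dots\times_M\cG$. Each fibre of $v_j:\cG_k\to M$ is a product of $k$ source fibres.
\item[(X3)] The map $(g_{0k};g_{01},\dots,g_{k-1,k}):X_k\to Y\times\overline Y^{\,k}$ is a Lagrangian immersion, where the bar reverses the symplectic form.
\end{itemize}
We call $g_{0k}$ the \emph{output} and $g_{01},\dots,g_{k-1,k}$ the \emph{inputs}. The two degenerate 2-simplices of $h\in Y$ are denoted $(e,h,h)$ and $(h,e,h)$.

\subsection{Sheaves along connected fibres}

Let $q$ be a submersion from a manifold to $M$. A \emph{box} is a connected open set $V$ isomorphic to $q(V)\times\R^d$ over $M$. A sheaf of sets is \emph{$q$-constant} if every point lies in a box $V$ on which the sheaf is pulled back from $q(V)$. A sheaf on an \'etale stack is an equivariant sheaf on a chart, and its sections are the invariant sections.

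\begin{lemma}\label{lem:mono}
Let $q:\cX\to M$ be a submersion from an \'etale stack, with 1-connected fibres and a section $e$. For a $q$-constant sheaf $\cS$ on $\cX$, the restriction $\Gamma(\cX,\cS)\to\Gamma(M,e^{-1}\cS)$ is bijective.
\end{lemma}

\begin{proof}
On each fibre $\cS$ is locally constant, hence constant. So a section along $e$ determines a unique germ at every point $y$, by continuation along a path in the fibre from $e(q(y))$ to $y$. Such a path is covered by finitely many boxes, joined by local bisections of the presenting groupoid. The same chain of boxes computes the continuation for all points near $y$. Hence these germs form a section.
\end{proof}

\begin{lemma}\label{lem:coh}
For every sheaf $\cF$ of abelian groups on $M$, the map $\bs^*:H^m(M,\cF)\to H^m(\cG,\bs^{-1}\cF)$ is bijective for $m\le2$.
\end{lemma}

\begin{proof}
The boxes for $\bs$ form a basis of $Y$. Hence $\cG$ has an \'etale hypercover $V_\bullet$ \cite{AM} in which each $V_p$ is a disjoint union of boxes. For a box $V$, homotopy invariance \cite[\S2.7]{KS} gives
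\[
R\Gamma(V,\bs^{-1}\cF)=R\Gamma(\bs(V),\cF)=R\mathrm{Hom}(\Z_{\bs(V)},\cF),
\]
where $\Z_{\bs(V)}$ is extended by zero. Let $C_p$ be the direct sum of these sheaves over the boxes of $V_p$. The face maps make $C_\bullet$ a chain complex of sheaves on $M$, augmented to $\Z_M$, and descent gives $R\Gamma(\cG,\bs^{-1}\cF)=R\mathrm{Hom}(C_\bullet,\cF)$.

Over $x\in M$, the hypercover restricts to a hypercover of the source fibre by disjoint unions of copies of $\R^n$. The stalk of $C_\bullet$ at $x$ is the chain complex of its components, so it computes the homology of that fibre. Therefore $H_0(C_\bullet)=\Z_M$ and $H_1(C_\bullet)=H_2(C_\bullet)=0$. It follows that $\mathrm{Ext}^m(\Z_M,\cF)\to\mathrm{Ext}^m(C_\bullet,\cF)$ is bijective for $m\le2$.
\end{proof}

\subsection{Cotangent charts}

Let $\cO$ be the sheaf of complex smooth functions on $M$, and $\cO^\times$ its sheaf of units.

\begin{defi}\label{def:chart}
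The chart $Y$ is a \emph{cotangent chart} if
\begin{enumerate}
\item $Y$ is symplectically an open subset of some $T^*N$, the manifold $M$ is a union of components of $N$, and $e$ is the zero section over $M$;
\item $\bs^*:H^m(M,\cF)\to H^m(Y,\bs^{-1}\cF)$ is bijective for $m=1,2$ when $\cF$ is $\cO$, $\cO^\times$ or the constant sheaf $\R$.
\end{enumerate}
\end{defi}

Cotangent charts exist. By the Lagrangian neighborhood theorem, a neighborhood $U$ of $M$ in any chart as above embeds in $T^*M$. Shrink it until $\bs:U\to M$ is a tubular neighborhood. Then add disjointly a countable family of Darboux boxes with contractible bases which covers $\cG$. If $\cG$ is itself an open subset of $T^*M$ with the zero section as unit, we may also take $Y=\cG$, by Lemma \ref{lem:coh}. From now on $Y$ is any cotangent chart.

\begin{lemma}\label{lem:split}
For $\cF=\R$, $\cO$ or $\cO^\times$, every central extension of the \'etale groupoid $B$ by the sheaf $\bs^{-1}\cF$ splits.
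\end{lemma}

\begin{proof}
Such an extension is a gerbe on $\cG$ with band $\bs^{-1}\cF$, together with an object over $Y$. A splitting is a descent datum for this object. The class of the gerbe vanishes on $M\subset Y$, so it vanishes by Lemma \ref{lem:coh}. Choose an object over $\cG$. Over $Y$ it differs from the given object by a torsor, and this torsor is pulled back from $M$ by Definition \ref{def:chart}. After twisting the global object by that torsor, it restricts to the given one.
\end{proof}

\section{Quantizations}

\subsection{Oscillatory kernels}

We recall the semiclassical calculus in the form we need; see \cite{Du}, \cite[Chapter 8]{GS} and \cite{Zw}. Symbols and amplitudes have expansions in nonnegative integer powers of $\hbar$, and everything is taken microlocally modulo $O(\hbar^\infty)$. By ``symbol'' we mean the principal symbol.

For an open set $V\subset T^*N$, let $\cM(V)$ be the space of \emph{wave functions microlocalized in $V$}, modulo $O(\hbar^\infty)$. These are the families $u_\hbar\in C^\infty(N)$ with support in a fixed compact set and $L^2$-norm $O(\hbar^{-m})$ for some $m$, such that $u=\mathrm{Op}_\hbar(\chi)u+O(\hbar^\infty)$ for some $\chi\in C_c^\infty(V)$.

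\begin{itemize}
\item[(O1)] Pseudodifferential operators form a sheaf of algebras $\Psi$ on $T^*N$. A choice of full symbol identifies it with $C^\infty[[\hbar]]$, equipped with a star product for the canonical bracket.

\item[(O2)] Let $\Lambda\to Y\times\overline Y^{\,k}$ be a Lagrangian immersion. A \emph{phase} is a local primitive $\psi$ of the Liouville form on $\Lambda$. Consider the $k$-linear operators with kernels
\[
\hbar^{-(kn+m)/2}\int_{\R^m}e^{i\varphi/\hbar}\,a\,d\theta,
\]
where $\varphi$ is a nondegenerate generating family of $\Lambda$ with critical value $\psi$. They form a sheaf on the domain of $\psi$, locally isomorphic to $C^\infty_\Lambda[[\hbar]]$. Its reduction modulo $\hbar$ is the sheaf of symbols, the sections of a line bundle. A kernel is \emph{elliptic} if its symbol vanishes nowhere.

A pseudodifferential operator $P$ on $N^{k+1}$ acts on kernels, and multiplies their symbols by the restriction of its own. If this restriction is zero, then $P/i\hbar$ acts on symbols as a first order operator. Its vector field is, up to a fixed sign, the Hamiltonian vector field of the symbol of $P$.

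\item[(O3)] Suppose that the output map of one Lagrangian is transverse to an input map of another. Then inserting the first operator into the second gives, at each point of the fibre product, the germ of a kernel on the composed Lagrangian. Phases add, and symbols multiply up to a nowhere vanishing factor. The full amplitude is given by bidifferential operators. Elliptic kernels on the graph of a symplectomorphism are invertible, and conjugation by them transports the symbols of $\Psi$ along that symplectomorphism.
\end{itemize}

We write $\cI(\Lambda)$ for the sheaf of sets consisting of a phase and a kernel with that phase. By (X3) we have sheaves $\cI(X_k)$. The sections of $\cI(X_1)$ with phase zero form $\Psi$. The kernels with $k=0$ and phase zero on $M\subset Y$ are the non-oscillating functions $f\in\cA$. All compositions below are transverse by (X1). We write identities between germs of operators with dummy arguments $u,v,w$.

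\begin{defi}\label{def:quant}
A \emph{quantization} of $X$ is an elliptic section $\mu$ of $\cI(X_2)$ such that
\begin{enumerate}
\item (associativity) the germs of $\mu$ at the faces of every 3-simplex satisfy
\begin{equation}\label{eq:assoc}
\mu_{023}\big(\mu_{012}(u,v),w\big)=\mu_{013}\big(u,\mu_{123}(v,w)\big);
\end{equation}
\item (unit) $\mu_{(e,h,h)}(1,u)=u=\mu_{(h,e,h)}(u,1)$ for every $h\in Y$.
\end{enumerate}
An \emph{equivalence} $\mu\to\mu'$ is an elliptic section $P$ of $\cI(X_1)$ with $P1=1$ and $P\mu(u,v)=\mu'(Pu,Pv)$.
\end{defi}

\subsection{Transport equations}

\begin{lemma}\label{lem:transport}
Let $\Lambda$ be as in \textup{(O2)}, let $q:\Lambda\to M$ be a submersion, and let $\star$ be a star product. For $l$ in a finite set, suppose given a map $v_l:\Lambda\to M$, and a left action $\lambda_l$ and a right action $\rho_l$ of $(\cA,\star)$ on kernels by pseudodifferential operators. Assume that
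\begin{enumerate}
\item any two distinct actions commute;
\item the symbols of $\lambda_l(f)$ and $\rho_l(f)$ both restrict to $v_l^*f$;
\item the vector fields of the operators $D^l_f=(\lambda_l(f)-\rho_l(f))/i\hbar$ define an isomorphism $\bigoplus_lv_l^*T^*M\to\ker dq$.
\end{enumerate}
Then the $D_f^l$ induce a flat connection on the symbol bundle along the fibres of $q$. Over a small box with a fixed phase, every flat symbol is the symbol of a solution of
\[
D^l_fK=0\qquad\text{for all $l$ and $f$}.
\]
The sheaf $\cS\subset\cI(\Lambda)$ of solutions is $q$-constant.
\end{lemma}

\begin{proof}
Put $[f,g]=(f\star g-g\star f)/i\hbar$. From the first assumption,
\begin{equation}\label{eq:D}
D^l_{f\star g}=\lambda_l(f)D^l_g+\rho_l(g)D^l_f,\qquad
[D^l_f,D^{l'}_g]=\delta_{ll'}D^l_{[f,g]}.
\end{equation}
Let $\nabla^l_f$ be the operator induced on symbols. The first identity shows that $\nabla^l_f$ at a point $y$ depends only on $df$ at $v_l(y)$. By the third assumption these operators define a connection $\nabla$ along the fibres. It is flat by the second identity.

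Start with any kernel $K$ having the given flat symbol. Suppose that all $D^l_fK$ are divisible by $\hbar^m$, where $m\ge1$, and let $\epsilon^l(f)$ be the symbol of $\hbar^{-m}D^l_fK$. Apply \eqref{eq:D} to $K$. The first identity says that $\epsilon$ is a 1-form along the fibres with values in the symbol bundle. The second says that it is $\nabla$-closed. The Poincar\'e lemma on the box gives $\epsilon=\nabla a$. Subtracting $\hbar^m$ times a kernel with symbol $a$ replaces $m$ by $m+1$. The corrections converge $\hbar$-adically to a solution.

Thus the solutions with a fixed phase over a small box $V$ form a complete torsion-free $\C[[\hbar]]$-module, whose reduction modulo $\hbar$ is the space of flat symbols. For a box $V'\subset V$, restriction from $V\cap q^{-1}(q(V'))$ to $V'$ is bijective on flat symbols, and hence on solutions. Since the phases form a locally constant sheaf, $\cS$ is $q$-constant.
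\end{proof}

\section{From quantizations to star products}

The passage in both directions goes through the following linear data.

\begin{defi}
A \emph{left structure} for a star product $\star$ consists of
\begin{enumerate}
\item a homomorphism $L:(\cA,\star)\to\Psi(Y)$ of $\C[[\hbar]]$-algebras, such that $L(f)$ has symbol $\bt^*f$ and $L(f)1=f$;
\item an elliptic section $F$ of $\cI(B)$, for the Lagrangian immersion $B\to Y\times\overline Y$, such that $F_{bb'}=F_bF_{b'}$ and $F_bL(f)=L(f)F_b$.
\end{enumerate}
A \emph{right action} for $(L,F)$ is an anti-homomorphism $R:(\cA,\star)\to\Psi(Y)$, such that $R(f)$ has symbol $\bs^*f$, commutes with $L$ and $F$, and satisfies $R(f)1=f$.
\end{defi}

The operators $F_b$ lift the actions of (X2) to $\cI(X_k)$. When a bigon $b$ changes the output edge, we compose with $F_b$. When it changes an input edge, we precompose with $F_b^{-1}$. When it changes another edge, we keep the germ. For $k=1$ this is conjugation. Sections fixed by these actions are called \emph{invariant}. For $K\in\cI(X_k)$ we also have one \emph{vertex equation} for each vertex, to hold for all $f$:
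\begin{align*}
(V_0)\quad& L(f)K(u_1,\dots,u_k)=K(L(f)u_1,\dots,u_k),\\
(V_l)\quad& K(\dots,R(f)u_l,u_{l+1},\dots)=K(\dots,u_l,L(f)u_{l+1},\dots),\qquad 0<l<k,\\
(V_k)\quad& K(u_1,\dots,R(f)u_k)=R(f)K(u_1,\dots,u_k).
\end{align*}

\begin{prop}\label{prop:down}
Let $\mu$ be a quantization. Put $f\star g=\mu(f,g)$ along $M\subset X_2$, and
\[
L(f)=\mu_{(e,h,h)}(f,\cdot),\qquad R(f)=\mu_{(h,e,h)}(\cdot,f),\qquad F_b=\mu_b(1,\cdot).
\]
Then $\star$ is a star product, $(L,F)$ is a left structure for it, and $R$ is a right action. Moreover $\mu$ is invariant and satisfies the three vertex equations.
\end{prop}

\begin{proof}
By the unit axiom and (O3), $L(f)$ and $R(f)$ are pseudodifferential, with symbols $\bt^*f$ and $\bs^*f$. The product $f\star g=L(f)g=R(g)f$ is bidifferential, equals $fg$ modulo $\hbar$, and has unit $1$. We apply \eqref{eq:assoc} to four kinds of 3-simplices.

Suppose that the face $012$ is totally degenerate. The other faces are bigons $b$, $b'$ and $bb'$, and we obtain
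\[
\mu_{bb'}(f\star g,w)=\mu_b(f,\mu_{b'}(g,w)).
\]
Hence $L(f\star g)=L(f)L(g)$, $F_{bb'}=F_bF_{b'}$, and $\mu_b(f,\cdot)=L(f)F_b=F_bL(f)$. In particular $\star$ is associative. Its commutator is $[L(f),L(g)]1=i\hbar\{f,g\}+O(\hbar^2)$, because $\bt$ is Poisson.

Suppose that the edge $01$ is degenerate. Then the faces $012$ and $013$ are bigons $b$ and $b'$, and
\[
\mu_{023}(L(f)F_bv,w)=L(f)F_{b'}\,\mu_{123}(v,w).
\]
This gives $(V_0)$, and invariance for the first input and the output.

Suppose that the face $012$ is $(h,e,h)$. Then $123$ is a bigon $b$, and
\[
\mu_{023}(R(f)u,w)=\mu_{013}(u,L(f)F_bw).
\]
This gives $(V_1)$, and invariance for the second input.

Finally, repeating the last vertex of a 2-simplex and taking $w=f$ gives $(V_2)$. At bigons, $(V_2)$ says that $R$ commutes with $L$ and $F$. At $(h,e,h)$ it says that $R$ is an anti-homomorphism.
\end{proof}

\section{From star products to quantizations}

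\begin{thm}\label{thm:up}
Every star product is equivalent to one which has a left structure. Every left structure comes from a unique quantization.
\end{thm}

\subsection{The construction of $L$ and $F$}

\begin{lemma}\label{lem:L}
For every star product there is a homomorphism $L:(\cA,\star)\to\Psi(Y)$ with full symbol $\sum_m\hbar^mL_m$, where $L_0=\bt^*$ and the $L_m$ are differential operators along $\bt$.
\end{lemma}

\begin{proof}
We use two complexes. The first is the complex of polydifferential Hochschild cochains of $C^\infty(M)$ with values in $C^\infty(Y)$. It is the pull-back by $\bt$ of the usual complex of vector bundles on $M$. So the Hochschild--Kostant--Rosenberg theorem applies \cite[\S4.6]{Ko}: the skew part of a 2-cocycle is a section of $\wedge^2\bt^*TM$, and a symmetric 2-cocycle is a coboundary.

The second is $\Gamma(\wedge^\bullet\bt^*TM)$, with the Chevalley--Eilenberg differential $d$ of the action $f\cdot a=\{\bt^*f,a\}$. Since $\bt^*T^*M=\ker d\bs$, this is the de Rham complex along the fibres of $\bs$. Its second cohomology is $H^2(Y,\bs^{-1}\cO)=H^2(M,\cO)=0$.

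Start with $L=\bt^*$. Suppose that for some $m\ge1$
\[
E(f,g):=L(f)L(g)-L(f\star g)=\hbar^mE_m(f,g)+O(\hbar^{m+1}).
\]
Associativity of the two products gives
\[
L(f)E(g,h)-E(f\star g,h)+E(f,g\star h)-E(f,g)L(h)=0,
\]
so $E_m$ is a Hochschild cocycle. Its skew part is a multiple of the section $\beta$ defined by
\[
\tfrac1{i\hbar}[L(f),L(g)]-L([f,g])=\hbar^{m-1}\beta(f,g)+O(\hbar^m).
\]
The two Jacobi identities give $d\beta=0$.

If $m=1$, then $\beta=0$ because $\bt$ is Poisson. If $m\ge2$, write $\beta=d\gamma$ and replace $L$ by $L-\hbar^{m-1}\gamma$. Since $\gamma$ is a derivation and $2m-2\ge m$, we still have $E=O(\hbar^m)$, and now $\beta=0$. In both cases $E_m$ is symmetric, so we can remove it by changing $L$ in order $\hbar^m$. Each coefficient of $L$ is changed at most twice, so the process converges.
\end{proof}

The element $L(1)$ is an invertible idempotent, hence equal to $1$. The operator $Tf=L(f)1$ is a series of differential operators with $T=\id+O(\hbar)$ and $T1=1$. We transport $\star$ by $T$ and replace $L$ by $LT^{-1}$. This changes the star product by an equivalence and achieves $L(f)1=f$.

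\begin{lemma}\label{lem:F}
This $L$ is part of a left structure $(L,F)$.
\end{lemma}

\begin{proof}
Germs of phases on $B$ form a central extension of $B$ by $\R$. By Lemma \ref{lem:split} there is a global phase $\psi$ with $\psi(bb')=\psi(b)+\psi(b')$.

Let $\cJ$ be the sheaf on $B$ of elliptic kernels $K$ with phase $\psi$ such that $L(f)K=KL(f)$ for all $f$. Lemma \ref{lem:transport} applies to this equation with $q=\bs$. So the stalks of $\cJ$ are nonempty, and its germs form a groupoid over $B$. On the identity bigons, $\cJ$ consists of the units of the commutant $\cZ\subset\Psi$ of $L$. Since $1\in\cZ$, the same lemma gives $\cZ/\hbar\cZ=\bs^{-1}\cO$.

Let $\cJ_m$ be the quotient of $\cJ$ modulo $\hbar^{m+1}$. Then $\cJ_0\to B$ is an extension by $\bs^{-1}\cO^\times$, and $\cJ_m\to\cJ_{m-1}$ is an extension by $\bs^{-1}\cO$. These extensions are central by (O3), because bigons preserve $\bs$. By Lemma \ref{lem:split} the first one splits. Given a splitting $B\to\cJ_{m-1}$, the pull-back of $\cJ_m$ along it also splits, so the splitting lifts to $\cJ_m$.

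We obtain a compatible sequence of global sections. In each local trivialization of (O2) they determine a formal amplitude. The resulting section $F$ of $\cJ$ is multiplicative.
\end{proof}

This proves the first half of Theorem \ref{thm:up}. From now on we fix a left structure $(L,F)$.

\subsection{The construction of $R$ and $\mu$}

\begin{prop}\label{prop:ext}
Let $1\le k\le3$ and $0\le j\le k$. Unless $k=j=1$, suppose that a right action $R$ is given. Consider the invariant sections $K$ of $\cI(X_k)$ whose phase vanishes on $M$ and which satisfy $(V_l)$ for all $l\ne j$. Then
\[
K\longmapsto K(1,\dots,1)
\]
is a bijection from these sections onto $\cA$. If $K(1,\dots,1)=1$, then $K$ is elliptic.
\end{prop}

\begin{proof}
The left side of $(V_l)$ is a left action $\lambda_l$ on $K$, and the right side is a right action $\rho_l$. Distinct actions commute, and both symbols restrict to $v_l^*f$.

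Write $g_1,\dots,g_k$ for the inputs. The vector field of $D^l_f$ moves $g_l$ by the Hamiltonian vector field of $\pm\bs^*f$, and $g_{l+1}$ by that of $\pm\bt^*f$. It fixes the other inputs, and therefore all vertices except $v_l$. For $l\neq j$, the resulting map $\bigoplus_{l\ne j} v_l^*T^*M\to\ker dv_j$ is injective. Indeed $g_j$ is moved only by the summand $l=j-1$, and $g_{j+1}$ only by $l=j+1$, and one continues outwards. Both sides have rank $kn$, so the map is an isomorphism.

By Lemma \ref{lem:transport}, the sheaf $\cS$ of solutions is $v_j$-constant. The bigons preserve it, so it is a sheaf on $\cG_k$. By (X2) and Lemma \ref{lem:mono}, its invariant sections correspond bijectively to its sections along $M$.

Take a small box $V$ which contains the part of $M$ over $v_j(V)$, with the phase that vanishes on $M$. Evaluation at $(1,\dots,1)$ is a $\C[[\hbar]]$-linear map from the solutions on $V$ to $C^\infty(v_j(V))[[\hbar]]$. By (O3), its reduction modulo $\hbar$ is the restriction of flat symbols to $M$, up to a nowhere vanishing factor. This reduction is bijective, and hence so is the map. Finally, a flat symbol which does not vanish on $M$ vanishes nowhere.
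\end{proof}

Take first $k=j=1$. For every $f$ we obtain a unique invariant section $R(f)$ which commutes with $L$ and has $R(f)1=f$. Its phase is invariant, locally constant and zero on $M$, so it is zero. Its symbol is invariant, locally constant along the source fibres and equal to $f$ on $M$, so it is $\bs^*f$. Moreover
\[
R(g)f=R(g)L(f)1=L(f)g=L(f)L(g)1=f\star g .
\]
By uniqueness, $R$ is linear and $R(g)R(f)=R(f\star g)$. Thus $(L,F)$ has exactly one right action.

Now take $k=2$ and $j=1$. We define $\mu$ to be the invariant solution of $(V_0)$ and $(V_2)$ with $\mu(1,1)=1$. It is elliptic, and
\begin{equation}\label{eq:star}
\mu(f,g)=\mu(L(f)1,R(g)1)=L(f)R(g)1=f\star g .
\end{equation}

\subsection{Proof that $\mu$ is a quantization}

\subsubsection*{The unit axiom}
The germs $\mu_{(e,h,h)}(1,\cdot)$ form a section of $\cI(X_1)$. It is invariant, because a bigon $h\to h'$ applied to both edges turns $(e,h,h)$ into $(e,h',h')$. It commutes with $R$ and fixes $1$. By Proposition \ref{prop:ext} with $k=1$ and $j=0$, it is the identity. In the same way $\mu_{(h,e,h)}(\cdot,1)$ commutes with $L$ and is the identity.

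\subsubsection*{The middle vertex}
Fix $f$. The two sections $\mu(R(f)u,v)$ and $\mu(u,L(f)v)$ are invariant. They satisfy $(V_0)$ and $(V_2)$ because $L$ and $R$ commute. By \eqref{eq:star}, both send $(1,1)$ to $f$. So they are equal, and $\mu$ satisfies $(V_1)$.

\subsubsection*{Associativity}
The two sides of \eqref{eq:assoc} are sections $K$ and $K'$ of $\cI(X_3)$ whose phases vanish on $M$. They are invariant since $\mu$ is; on the edges $02$ and $13$ the factors $F_b$ and $F_b^{-1}$ cancel. The three vertex equations of $\mu$ imply all four vertex equations for both $K$ and $K'$. For example,
\[
\mu(\mu(u,R(f)v),w)=\mu(R(f)\mu(u,v),w)=\mu(\mu(u,v),L(f)w)
\]
is $(V_2)$ for $K$, and
\[
L(f)\mu(\mu(u,v),w)=\mu(L(f)\mu(u,v),w)=\mu(\mu(L(f)u,v),w)
\]
is $(V_0)$. The other two equations for $K$ involve only one copy of $\mu$, and $K'$ is treated symmetrically. Both sections send $(1,1,1)$ to $1$. By Proposition \ref{prop:ext}, $K=K'$.

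\subsubsection*{Uniqueness}
By the unit axiom, $(V_0)$ and invariance, we have $\mu_b(f,\cdot)=L(f)F_b$. So the left structure of $\mu$ is $(L,F)$. Any other quantization with this left structure has the same right action. By Proposition \ref{prop:down} it satisfies the conditions which define $\mu$, so it equals $\mu$. This finishes the proof of Theorem \ref{thm:up}.

\section{One-to-one correspondence between quantizations and star products}

\begin{proof}[Proof of Theorem \ref{thm:main}]
An equivalence $P:\mu\to\mu'$ acts on $\cA$ as a series $T=\id+O(\hbar)$ of differential operators, and $T$ is an equivalence of the star products. So we have a functor. It is essentially surjective by Theorem \ref{thm:up}.

Let $\mu$ and $\mu'$ have left structures $(L,F)$ and $(L',F')$, and let $T$ be an equivalence of their star products. An equivalence $P$ which induces $T$ must satisfy
\begin{equation}\label{eq:P}
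L'(Tf)\,P=P\,L(f),\qquad F'_bP=PF_b,\qquad P1=1 .
\end{equation}
The proof of Proposition \ref{prop:ext} for $k=j=1$ applies without change when $(L'T,F')$ acts on the output and $(L,F)$ on the input. Hence \eqref{eq:P} has exactly one solution $P$, and it is elliptic. It induces $T$, because
\[
Pf=PL(f)1=L'(Tf)1=Tf .
\]
The quantization $P^{-1}\mu'(Pu,Pv)$ therefore has the left structure $(L,F)$. By Theorem \ref{thm:up} it equals $\mu$. So $P$ is an equivalence and the functor is fully faithful. The last assertion of the theorem follows from Kontsevich's classification.
\end{proof}

\section{Comments on the resulting products}

\subsection{Near the units}

In one important case the equivalence in Theorem \ref{thm:up} is unnecessary. Let $\widehat\Psi$ be the algebra of Taylor series along $M$ of elements of $\Psi$. The action of $\Psi$ on $\cA$ factors through $\widehat\Psi$, which acts faithfully.

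\begin{lemma}\label{lem:exact}
Suppose that each operator $g\mapsto f\star g$ lies in $\widehat\Psi$, and that its symbol is the Taylor series of $\bt^*f$. Then $\star$ is the star product of a quantization.
\end{lemma}

\begin{proof}
Let $L$ be as in Lemma \ref{lem:L}. We solve $L(f)\widehat P=\widehat P\circ(f\star\cdot)$ in $\widehat\Psi$ by the induction of Lemma \ref{lem:transport}. The Poincar\'e lemma along $\bs$ holds globally for Taylor series along $M$, so there is a solution with symbol of the form $e^b$. By Borel's lemma it is the Taylor series of an invertible $P\in\Psi(Y)$. The homomorphism $P^{-1}LP$ acts on $\cA$ by left multiplication, so it already satisfies $L(f)1=f$. Now apply Lemma \ref{lem:F} and Theorem \ref{thm:up}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
The degenerate simplices give sections along $M$ of the \'etale maps in (X1). These extend to neighborhoods of $M$, uniquely as germs, and hence compatibly with the face maps. The section of $X_2$ is the multiplication of the local symplectic groupoid in $T^*M$. Let $*$ be the operator whose kernel is $\mu$ on this section. Choose $W$ so small that every composable triple in $W$ lifts to a 3-simplex whose faces lie in the section. Then \eqref{eq:assoc} is the required associativity. Theorem \ref{thm:main} lets us prescribe the class of the star product.

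Let $M=\R^n$. Near the units, the two input momenta and the output position are coordinates on the graph of multiplication, so the kernel has the form \eqref{eq:intro}. The $m$-th term of Kontsevich's formula has order at most $m$ in each argument, so left multiplications lie in $\widehat\Psi$. By \cite{CD,Ca}, their symbols are given by the Taylor series of Karasev's symplectic realization near the zero section of $T^*\R^n$. Any symplectic realization with a Lagrangian section is isomorphic, near that section, to the target map of the local symplectic groupoid \cite{CoDW}. We use this isomorphism to build the cotangent chart, and apply Lemma \ref{lem:exact}.
\end{proof}

\subsection{The global algebra and its involution}

Wave functions on the stack are wave functions on the chart, identified along bigons. Precisely, $\fA$ is the quotient of $\cM(Y)$ by the span of all $u-F_Ou$. Here $O\subset B$ is an open bisection, $F_O$ is the operator with kernel $F|_O$, and $u$ is microlocalized in the domain of $O$.

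\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $u,v\in\cM(Y)$. Cut $u\otimes v$ into small pieces by a microlocal partition of unity. To each piece apply $\mu$ along a local section of $X_2\to Y\times_MY$; pieces away from $Y\times_MY$ contribute zero. Near any point, two local sections differ by a bigon on the output edge. By invariance, the sum in $\fA$ is therefore independent of the sections. Passing to a common refinement shows that it is independent of the partition. Invariance for the input edges shows that it depends only on the classes of $u$ and $v$.

To prove associativity, cut $u\otimes v\otimes w$ into pieces over which $X_3$ has a section. Compute both triple products with the faces of this section and apply \eqref{eq:assoc}.

Now suppose that $\overline{f\star g}=\bar g\star\bar f$. Let $E\subset X_2$ consist of the simplices $(g,g',e)$. This is the bibundle of the inverse map \cite[Section 8]{Z1}. It is locally the graph of an anti-symplectomorphism exchanging $\bs$ and $\bt$, and its quotient by bigons is $\cG$. Complex conjugation covers the anti-symplectomorphism $p\mapsto-p$ of $T^*N$. So $E$ carries a sheaf of antilinear operators $Ju=K\bar u$, with $K$ as in (O2). On this sheaf consider the equation
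\[
JL(\bar f)=R(f)J .
\]
By our assumption the left side is a left action of $\cA$, and the right side is a right action. The proof of Proposition \ref{prop:ext} gives a unique invariant solution with $J1=1$. It is elliptic, and $Jf=\bar f$.

The remaining identities follow from uniqueness. The operators $JR(f)$ and $L(\bar f)J$ solve the same equation and agree on $1$, so they are equal. Two simplices $(g,g',e)$ and $(g',g'',e)$ determine a bigon $b:g\to g''$. The germs $F_b^{-1}J^2$ form an invariant section of $\cI(X_1)$ which commutes with $L$ and fixes $1$, so they are the identity. Finally, inverting the edges of a 2-simplex gives a 2-simplex with the inputs exchanged. Hence $J^{-1}\mu(Jv,Ju)$ is an invariant section of $\cI(X_2)$. It satisfies $(V_0)$ and $(V_2)$ and sends $(1,1)$ to $1$, so it equals $\mu(u,v)$. Thus $J$ induces an antilinear anti-automorphism of $\fA$ whose square is the identity.
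\end{proof}

\begin{remark}
If $\cG$ is a Hausdorff manifold, the $F_b$ merely glue the charts. Then $\cM(V)$ embeds in $\fA$ whenever $V\subset Y$ embeds in $\cG$. If $\cG=T^*M$, we may take $Y=\cG$, and a single Fourier integral operator makes all of $\cM(T^*M)$ an associative algebra.

If $\cG$ has isotropy, an automorphism $\sigma$ of a point imposes the relation $u=F_\sigma u$ in $\fA$, and $\fA$ can be small. For $M=S^2$ the isotropy is $\pi_2(S^2)=\Z$. There $F_\sigma$ commutes with $L$ and $R$, so it is a scalar, and the relation is a Bohr--Sommerfeld condition on $\hbar$. Integrality conditions thus arise only when we pass from the 2-groupoid to $\fA$. The quantization of the 2-groupoid itself is unobstructed.
\end{remark}

\end{document}
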